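\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\CMSO}{\mathrm{CMSO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\CGSO}{\mathrm{CGSO}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\anc}{\sqsubseteq}
\newcommand{\red}[1]{\langle #1\rangle}

\begin{document}

\title{Order-Invariant Logics and Modulo Counting:\\ One Forest Is Enough}
\author{Claude}
\date{Autonomous unpublished manuscript}
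\maketitle

\begin{abstract}
We study what first-order logic and monadic second-order logic ($\MSO$) gain from a linear order that they use in an invariant way.

We prove that every order-invariant sentence of first-order logic with modulo counting has a \emph{forest normal form}. Given any depth-first forest of the input structure, it suffices to guess a fixed number of sets and to evaluate a first-order formula that may count modulo fixed numbers but has no access to the order. This normal form is valid on all finite structures and can be computed in exponential time. The theorem and its method have the following consequences:
\begin{itemize}
\item On all finite structures, order-invariant first-order logic is contained in guarded second-order logic. On graphs, this is $\MSO$ with quantification over edge sets.
\item Order-invariant first-order logic is contained in plain $\MSO$ on every class that excludes some complete bipartite graph as a subgraph.
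\item On a subgraph-closed class of graphs, order-invariant $\MSO$ has the same expressive power as $\MSO$ with modulo counting if, and only if, the class excludes a topological minor.
\end{itemize}
\end{abstract}

\section{Introduction}

First-order logic ($\FO$) cannot say that a set has an even number of elements, and neither can $\MSO$. One remedy is to add counting to the syntax. Kuske and Schweikardt \cite{KS17} gave a common framework for such extensions of $\FO$. They proved that, on structures of bounded degree, each of its formulas can be brought into a Hanf normal form in elementary time. For unary counting quantifiers, the strictest version of this normal form exists precisely for the ultimately periodic ones, that is, for threshold and modulo counting \cite{HKS16}.

A second remedy is to give formulas access to a linear order and to demand that their truth does not depend on it. With such an invariant order, $\MSO$ can count modulo any fixed number, and by an example of Gurevich even $\FO$ becomes stronger (see \cite{Lib04}). Normal forms are much harder to obtain here, because subformulas of an invariant formula need not be invariant. Order-invariant $\FO$ is still Gaifman-local \cite{GS00}. But once modulo counting is present, an invariant order destroys Hanf-locality, already on disjoint unions of cycles \cite{Nie07,HS16}. So the normal form of \cite{KS17} has no order-invariant counterpart, and a different description is needed.

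The customary yardstick is $\MSO$, and it leads to two questions.
\begin{enumerate}[(Q1)]
\item Is order-invariant $\FO$ contained in $\MSO$?
\item When does an invariant order give $\MSO$ nothing beyond modulo counting?
\end{enumerate}
Benedikt and Segoufin \cite{BS09} answered (Q1) positively for bounded degree and for bounded tree-width. Elberfeld, Frickenhaus, and Grohe \cite{EFG16} extended this to certain decomposable structures, including planar graphs. The general case is recorded as open in \cite{Gra21}, and the recent overview in \cite{GG26} lists no further cases. As to (Q2), the order gives nothing more on trees \cite{Cou96}, on graphs of bounded tree-width, and on planar graphs \cite{EFG16}. Ganzow and Rubin \cite{GR08} showed that it does give more in general.

The known positive results either define an order outright or cut the structure along separators of bounded size. Then the pieces have boundedly many types, and a formula can guess the type of every piece. A general structure has no such decomposition. It does have a depth-first forest, but a subtree may be attached to arbitrarily many ancestors, so there are too many types to guess. Nor can we compute the types by recursion on the forest, whose depth is unbounded.

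Our main result removes this obstacle. We replace the recursion on depth by a recursion on quantifier rank, which needs only a bounded amount of advice at each element. This yields a normal form for order-invariant $\FO$ with modulo counting on \emph{all} finite structures. We apply the normal form and its construction as follows.
\begin{itemize}
\item We answer (Q1) positively on all finite structures if $\MSO$ may also quantify over sets of edges of the Gaifman graph. With modulo counting on both sides, the containment extends to $\FO$ with a family of unary counting quantifiers exactly when these are ultimately periodic.
\item We answer (Q1) positively, for plain $\MSO$, on every class that excludes some $K_{t,t}$ as a subgraph. This covers bounded degree, excluded minors, bounded degeneracy, and all nowhere dense classes. It also covers classes, such as the graphs without $4$-cycles, whose average degree is unbounded.
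\item We answer (Q2) completely for subgraph-closed classes of graphs. The dividing line is the exclusion of a topological minor.
\end{itemize}
We do not settle (Q1) for plain $\MSO$ on all finite structures.

Several ingredients come from earlier work. Depth-first forests, and the sorting of siblings by their attachments, are used to define orders in \cite{Cou96,BC14}. Sorting siblings by type and then pumping appears in \cite{EEH17,EFG16}. Comparing nested sets by short formulas goes back to \cite{FG04}. Our lower bound adapts the divisibility query of \cite{GR08}. The new ingredients are the recursion on rank (Lemma~\ref{lem:select}) and a way to define a suitable forest with vertex sets only (Lemma~\ref{lem:forest}).

Section~\ref{sec:logics} fixes the logics. Section~\ref{sec:fnf} introduces the normal form and states the results as Theorems~\ref{thm:main} and~\ref{thm:apps}. The construction is in Section~\ref{sec:construction}, the applications are in Section~\ref{sec:applications}, and the lower bound is in Section~\ref{sec:lower}.

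\section{Logics with counting and an invariant order}\label{sec:logics}

We write $[n]$ for $\{1,\dots,n\}$. Signatures are finite and relational, and $\|\sigma\|$ is the sum of the arities in $\sigma$. A structure $\A$ has a finite non-empty universe $A$. Two distinct elements are \emph{adjacent} if they occur together in a tuple of some relation. This defines the \emph{Gaifman graph} of $\A$, and all graph-theoretic terms refer to it.

A structure \emph{excludes $K_{t,t}$} if it has no subgraph isomorphic to $K_{t,t}$. It \emph{excludes $K_h$ as a topological minor} if no subgraph is a subdivision of $K_h$. A class \emph{excludes a topological minor} if one $h$ works for all its members.

\begin{definition}[Logics]
For $p\ge1$, the logic $\FO_p$ extends $\FO$ by the quantifiers $\exists^{j\bmod p}x$, which state that the number of witnesses is congruent to $j$ modulo $p$. They are trivial for $p=1$, so we identify $\FO_1$ with $\FO$. The \emph{rank} of a formula is the nesting depth of its quantifiers.

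\emph{Guarded second-order logic} $\GSO$ \cite{GHO02} extends $\MSO$ by quantification over relations in which the entries of each tuple are all equal or occur together in a tuple of the structure. We only need sets of adjacent pairs. On graphs, $\GSO$ is as expressive as $\MSO_2$, that is, $\MSO$ with quantification over edge sets.

The logics $\CMSO$ and $\CGSO$ extend $\MSO$ and $\GSO$ by modulo quantifiers for all moduli.
\end{definition}

\begin{definition}[Invariance and representation]
Let $\varphi$ be a sentence over $\sigma\cup\{<\}$. It is \emph{order-invariant} on a class $\C$ of $\sigma$-structures if, for each $\A\in\C$, its truth in $(\A,<)$ is the same for all linear orders $<$ of $A$.

Let $\A'$ be $\A$ or an expansion of $\A$. A sentence $\psi$ \emph{represents} $\varphi$ on $\A'$ if
\[
 (\A,<)\models\varphi\text{ for all }{<}
 \quad\Longrightarrow\quad \A'\models\psi
 \quad\Longrightarrow\quad (\A,<)\models\varphi\text{ for some }{<}\,.
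\]
\end{definition}

If $\varphi$ is order-invariant, then a representing sentence is equivalent to it. We represent \emph{every} sentence, so our upper bounds need invariance only on the class under consideration. We treat sentences only, since free variables can be replaced by unary predicates that mark single elements.

\begin{example}[Niemist\"o \cite{Nie07}, see also \cite{HS16}]
A disjoint union of directed cycles is a permutation of its universe. Given an order, $\FO_2$ can compute the parity of the number of inversions. So order-invariant $\FO_2$ can say that the number of cycles of even length is even. This distinguishes one cycle of length $4n$ from two cycles of length $2n$, which no Hanf-local logic can do for all $n$.
\end{example}

\section{Forest normal form}\label{sec:fnf}

\subsection{Normal forests}

A \emph{forest} on $A$ is a partial order $\anc$ in which the set $P(v)=\{u:u\sqsubset v\}$ of proper ancestors of each $v$ is a chain. We write $T(v)=\{w:v\anc w\}$ for the subtree at $v$. Elements $v,v'$ are \emph{siblings} if $P(v)=P(v')$. In particular, every element is its own sibling, and all roots are siblings.

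A forest is \emph{normal} for $\A$ if any two adjacent elements are comparable. Every depth-first search forest of the Gaifman graph is normal. Call two sets \emph{separated} if they are disjoint and no element of one is adjacent to an element of the other. In a normal forest, the subtrees at distinct siblings are separated.

\begin{definition}[Forest normal form]
A sentence over $\sigma\cup\{\anc\}$ is in \emph{forest normal form} if it has the shape $\exists X_1\cdots\exists X_s\,\chi$, where the $X_j$ are set variables and $\chi$ is a first-order formula, possibly with modulo quantifiers.
\end{definition}

A forest carries no information on how siblings are arranged. In a structure with empty relations, for instance, all elements may be roots. Our main result states that this information is never needed.

\begin{theorem}\label{thm:main}
There is an algorithm with the following properties. Its input is a signature $\sigma$, a number $p\ge1$, and an $\FO_p$-sentence $\varphi$ over $\sigma\cup\{<\}$ of rank $k$. Its output is a sentence $\psi$ in forest normal form that represents $\varphi$ on $(\A,\anc)$, for every $\sigma$-structure $\A$ and every normal forest $\anc$ for $\A$. If $p=1$, then $\psi$ has no modulo quantifiers. The running time is
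\[
 \poly(\|\varphi\|)\cdot 2^{\poly(k+\|\sigma\|+\log p)}\,.
\]
\end{theorem}

\subsection{Removing the forest}

The next theorem collects our answers to (Q1) and (Q2).

\begin{theorem}\label{thm:apps}\
\begin{enumerate}[(a)]
\item On the class of all finite structures, order-invariant $\FO$ is contained in $\GSO$, and order-invariant $\FO_p$ is contained in $\CGSO$.
\item For every $t$, on the class of structures that exclude $K_{t,t}$, order-invariant $\FO$ is contained in $\MSO$, and order-invariant $\FO_p$ is contained in $\CMSO$.
\item On every class of structures that excludes a topological minor, order-invariant $\MSO$ and $\CMSO$ have the same expressive power.
\item There is an $\MSO$-sentence $\varphi$, order-invariant on all graphs, with the following property. If a subgraph-closed class $\C$ of graphs does not exclude a topological minor, then no $\CMSO$-sentence is equivalent to $\varphi$ on $\C$.
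\end{enumerate}
The translations in (a)--(c) are computable. For fixed $t$, those in (a) and (b) obey the time bound of Theorem~\ref{thm:main}.
\end{theorem}

Parts (a)--(c) are proved in Section~\ref{sec:applications}, and part (d) in Section~\ref{sec:lower}. The last two parts together give a dichotomy.

\begin{corollary}
On a subgraph-closed class $\C$ of graphs, order-invariant $\MSO$ and $\CMSO$ have the same expressive power if, and only if, $\C$ excludes a topological minor.
\end{corollary}

\section{Construction of forest normal forms}\label{sec:construction}

Throughout this section, $\sigma$, $p$, and $k$ are fixed. We shall define an ordered substructure of $\A$ that satisfies the same sentences of rank $k$ as some ordering of the whole of $\A$.

\subsection{Types over a set}

An \emph{ordered set} is a subset of $A$ together with a linear order on it. For disjoint ordered sets $X$ and $Y$, the sum $X+Y$ places $X$ before $Y$.

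Let $P\subseteq A$, let $X$ be an ordered set disjoint from $P$, and let $\bar a$ be a tuple in $X$. We define the \emph{rank-$i$ type} $\tp_i^P(X,\bar a)$ by induction.
\begin{itemize}
\item $\tp_0^P(X,\bar a)$ is the set of those statements $x_j=x_l$, $x_j<x_l$, and $R(z_1,\dots,z_r)$ that hold for $\bar a$. Here $R\in\sigma$, and each of $z_1,\dots,z_r$ is a variable $x_j$ or an element of $P$.
\item The \emph{census} of a finite family of types maps each type $\theta$ to the pair $(\min\{n_\theta,1\},\ n_\theta\bmod p)$, where $n_\theta$ is the number of occurrences of $\theta$ in the family. We let $\tp_{i+1}^P(X,\bar a)$ be the census of the family $\bigl(\tp_i^P(X,\bar ab)\bigr)_{b\in X}$.
\end{itemize}
We omit $\bar a$ if it is empty. By induction, the type of rank $i+1$ determines the type of rank $i$. Ordered sets with the same rank-$k$ type over $\emptyset$ induce ordered substructures that satisfy the same $\FO_p$-sentences of rank $k$. Note that the number of rank-$i$ types over $P$ grows with $|P|$.

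Let $e_i=(p+2)^i$. We write $m\sim_i n$ if $m=n$, or if $m,n\ge e_i$ and $m\equiv n \pmod{p^i}$. Let $\red m_i$ be the least number $n$ with $n\sim_i m$. Then $\red m_i\le m$ and $\red m_i<\ell_i$, where $\ell_i=e_i+p^i$.

The following lemma is a standard composition argument. What matters is that its bounds do not depend on $P$.

\begin{lemma}\label{lem:comp}
Let $P\subseteq A$, and let all ordered sets below be disjoint from $P$.
\begin{enumerate}[(a)]
\item If $X$ and $Y$ are separated, then $\tp_i^P(X+Y,\bar a\bar b)$ depends only on $\tp_i^P(X,\bar a)$ and $\tp_i^P(Y,\bar b)$.
\item Let $v\notin P\cup X$. Then $\tp_i^P(\{v\}+X,\bar a)$ depends only on $v$, on the positions of $v$ in $\bar a$, and on the rank-$i$ type over $P\cup\{v\}$ of $X$ with the other entries of $\bar a$.
\item Let $X_1,\dots,X_m$ be pairwise separated, and likewise $Y_1,\dots,Y_n$. Suppose that all these sets have the same rank-$i$ type over $P$ and that $m\sim_i n$. Then $X_1+\dots+X_m$ and $Y_1+\dots+Y_n$ have the same rank-$i$ type over $P$.
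\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $i$. For $i=0$, (a) holds because no tuple of a relation meets both $X$ and $Y$, and (b) and (c) are immediate. In the step for (a) and (b), the new element lies in one of the two summands. So the number of elements of a given rank-$i$ type is a sum of numbers that are known up to positivity and modulo $p$.

For the step in (c), let $m\sim_{i+1}n$. If $m=n$, we use (a). Otherwise $m,n\ge e_{i+1}\ge 2e_i+p^i$ and $m\equiv n\pmod{p^{i+1}}$. By (a) and the induction hypothesis, the rank-$i$ type of an element $b\in X_j$ in the sum is determined by $\tp_i^P(X_j,b)$ and the pair
\[
 \bigl(\red{j-1}_i,\ \red{m-j}_i\bigr).
\]
The same holds for the $Y_j$, with $n$ in place of $m$. All summands have the same census. It therefore suffices to show that each pair occurs equally often in the two sums, up to positivity and modulo $p$.

The first $e_i$ positions give the same pairs in both sums, and so do the last $e_i$. For the remaining positions, the pair depends only on $j\bmod p^i$, in the same way in both sums. Every residue occurs among these positions. Its numbers of occurrences in the two sums differ by $|m-n|/p^i$, which is a multiple of $p$.
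\end{proof}

\subsection{Faithful selections}

From now on, $\anc$ is a normal forest for $\A$. A \emph{selection} consists of a set $K\subseteq A$ and a relation $\lhd$ that linearly orders the elements of $K$ within each set of siblings. For $v\in A$, whether or not $v\in K$, we define the ordered set
\[
 T_K(v)\ =\ \{v\}+T_K(c_1)+\dots+T_K(c_m),
\]
where $c_1\lhd\dots\lhd c_m$ are the children of $v$ that belong to $K$. The \emph{core} $A_K$ is the sum of the sets $T_K(r)$ for the roots $r\in K$, taken in the order $\lhd$. For $K=A$, this gives a linear order on $A$ and on each subtree $T(v)$.

These ordered sets are first-order definable from $\anc$, $K$, and $\lhd$. Indeed, $w\in T_K(v)$ iff $v\anc w$ and every $u$ with $v\sqsubset u\anc w$ lies in $K$. Moreover, $w$ precedes $w'$ iff $w\sqsubset w'$ or there are siblings $u\lhd u'$ with $u\anc w$ and $u'\anc w'$.

\begin{definition}[Faithful selection]
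Siblings $v,v'$ are \emph{alike} if $T_K(v)$ and $T_K(v')$ have the same rank-$k$ type over $P(v)$. The selection is \emph{faithful} if, for every class $C$ of alike siblings, $C\cap K$ is an interval of $\lhd$ and $|C\cap K|\sim_k|C|$.
\end{definition}

\begin{lemma}\label{lem:faithful}
If the selection is faithful, then there is a linear order $<$ on $A$ such that $(A,<)$ and $A_K$ have the same rank-$k$ type over $\emptyset$.
\end{lemma}

\begin{proof}
Every class of alike siblings meets $K$. Extend $\lhd$ to all siblings so that each class is an interval, and take the resulting orders on $A$ and on the subtrees. We show by induction from the leaves that $T(v)$ and $T_K(v)$ have the same rank-$k$ type over $P(v)$.

Let $C$ be a class of alike children of $v$. By induction, all the sets $T(c)$ and $T_K(c)$ with $c\in C$ have the same type over $P(v)\cup\{v\}$. By Lemma~\ref{lem:comp}(c), so do the sums $\sum_{c\in C}T(c)$ and $\sum_{c\in C\cap K}T_K(c)$. We combine the classes by Lemma~\ref{lem:comp}(a) and add $v$ by Lemma~\ref{lem:comp}(b).

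The same argument, applied to the roots, proves the lemma.
\end{proof}

\subsection{Comparing types}

Formulas cannot name the types over $P(v)$, but they can compare them. Since $P(v)$ is a chain, we can order these types as follows.

The \emph{shape} of an atomic statement is obtained by replacing its elements of $P(v)$ by blanks. We order atomic statements first by shape, in some fixed way, and then lexicographically by the elements in the blanks. Two rank-$0$ types are compared at the first statement on which they differ. Two rank-$(i{+}1)$ types are compared at the first rank-$i$ type on which they differ, using a fixed order on the possible values of a census.

In this and the next subsection, ``formula'' means an $\FO_p$-formula over $\sigma\cup\{\anc\}$ that may have free set variables. Consider a family of types $\theta(\bar z)$, all of the same rank and with the same number of variables, where $\theta(\bar z)$ is a type over $P(z_1)$. We call it \emph{comparable} if some formula expresses $\theta(\bar z)\le\theta(\bar z')$ whenever $z_1$ and $z_1'$ are siblings.

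\begin{lemma}\label{lem:compare}\
\begin{enumerate}[(a)]
\item Let $F(\bar z)\subseteq A$ be definable, and let the family $\theta(\bar z,b)$, for $b\in F(\bar z)$, be comparable. Then the censuses of $\bigl(\theta(\bar z,b)\bigr)_{b\in F(\bar z)}$ form a comparable family.
\item Let $X(\bar z)\subseteq T(z_1)$ be a definable ordered set. Then the family $\tp_i^{P(z_1)}(X(\bar z),\bar a)$, indexed by $(\bar z,\bar a)$, is comparable for every $i$ and every length of $\bar a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A type on which the censuses for $\bar z$ and $\bar z'$ differ occurs in at least one of the two families. It is therefore $\theta(\bar z,b)$ or $\theta(\bar z',b)$ for some $b$, so we can quantify over such types by quantifying over $b$. The given formula also expresses equality of types. Hence existential and modulo quantifiers determine the values of both censuses on such a type. So we can say that the censuses are equal, or that the first has the smaller value on the first type where they differ. The new formula contains $\poly(p)$ copies of the given ones.

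(b) For $i=0$, we go through the finitely many shapes and quantify over the elements of $P(z_1)$ in their blanks. For $i+1$, we apply (a).
\end{proof}

\subsection{Defining a faithful selection}

The next lemma is the heart of the construction.

\begin{lemma}\label{lem:select}
There are formulas $\kappa(x,\bar X)$ and $\lambda(x,y,\bar X)$, depending only on $\sigma$, $p$, and $k$, with the following property. For every $\A$ and every normal forest for $\A$, there are values of the set variables $\bar X$ for which $\kappa$ and $\lambda$ define a faithful selection $(K,\lhd)$.
\end{lemma}

\begin{proof}
\emph{The intended order.} We first order all sets of siblings, working upwards from the leaves. Once the order on $T(v)$ is fixed, let
\[
 \tau_i(v)\ =\ \tp_i^{P(v)}(T(v))\qquad(0\le i\le k).
\]
We sort siblings lexicographically by $(\tau_0,\dots,\tau_k)$ and break ties arbitrarily.

The \emph{$i$-class} of $v$ is the set of its siblings $v'$ with $\tau_i(v')=\tau_i(v)$. Since $\tau_i$ determines $\tau_0,\dots,\tau_{i-1}$, every $i$-class is an interval of the sibling order. Let $\preceq_i$ be the lexicographic comparison of siblings by $(\tau_0,\dots,\tau_i)$. It is the order of the $i$-classes.

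\medskip
\emph{The advice.} Let $a_i(v)$ and $b_i(v)$ be the numbers of elements of the $i$-class of $v$ that come before and after $v$, respectively. For all $i\le k$ and all $v$, the sets $\bar X$ record the four numbers
\[
 \min\{a_i(v),\ell_i\},\qquad \min\{b_i(v),\ell_i\},\qquad
 \red{a_i(v)}_i,\qquad \red{b_i(v)}_i\,.
\]
We use one set for each possible value of each number. The first two numbers identify the first $\ell_i$ and the last $\ell_i$ elements of each $i$-class $C$, together with their order. The number $\red{|C|}_i$ can be read off the first element of $C$.

\medskip
\emph{Each $\preceq_i$ is definable from the advice.} We use induction on $i$. All siblings have the same $\tau_0$, so $\preceq_0$ is trivial. Suppose that $\preceq_i$ is definable and $i<k$. For every $y\in A$, we define a set $K_y$ by choosing from each $i$-class $C$ as follows.
\begin{itemize}
\item If $C$ contains an element $c\anc y$, we choose $c$, the first $\red{a_i(c)}_i$ elements of $C$, and the last $\red{b_i(c)}_i$ elements of $C$.
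\item Otherwise, we choose the first $\red{|C|}_i$ elements of $C$.
\end{itemize}
In the first case $c$ is unique, and the two chosen segments lie before and after $c$.

We order the siblings in $K_y$ by the intended order. Both $K_y$ and this order are definable with parameter $y$: between different $i$-classes we use $\preceq_i$, and within an $i$-class we use the advice. All ancestors of $y$ are chosen, so $y\in T_{K_y}(v)$ whenever $v\anc y$.

We claim that, for all $u\in A$,
\begin{align}
 \tp_i^{P(u)}(T(u))&=\tp_i^{P(u)}(T_{K_y}(u)) &&\text{if }u\not\anc y,\label{eq:one}\\
 \tp_i^{P(u)}(T(u),y)&=\tp_i^{P(u)}(T_{K_y}(u),y) &&\text{if }u\anc y.\label{eq:two}
\end{align}
The proof is by induction from the leaves. Consider an $i$-class $C$ of children of $u$. By induction, for all $c'\in C$ with $c'\not\anc y$, the sets $T(c')$ and $T_{K_y}(c')$ have one and the same rank-$i$ type. If $C$ contains no element $c\anc y$, we apply Lemma~\ref{lem:comp}(c) to $C$. If it contains such a $c$, we apply Lemma~\ref{lem:comp}(c) separately to the parts of $C$ before and after $c$, and we use \eqref{eq:two} for $c$. Parts (a) and (b) of Lemma~\ref{lem:comp} now give the claim for $u$.

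By \eqref{eq:two}, the type $\tau_{i+1}(v)$ is the census of the family
\[
 \Bigl(\tp_i^{P(v)}\bigl(T_{K_y}(v),y\bigr)\Bigr)_{y\in T(v)}\,.
\]
The ordered set $T_{K_y}(v)$ is definable from $(v,y)$. So these types are comparable by Lemma~\ref{lem:compare}(b), and the types $\tau_{i+1}(v)$ are comparable by Lemma~\ref{lem:compare}(a). Together with $\preceq_i$, this defines $\preceq_{i+1}$.

\medskip
\emph{The selection.} Let $K$ consist of the first $\red{|C|}_k$ elements of each $k$-class $C$, and let $\lhd$ be the intended order on them. Both are definable from $\preceq_k$ and the advice. The argument for \eqref{eq:one}, with $k$ in place of $i$, shows that $T_K(v)$ has type $\tau_k(v)$ for every $v$. So the classes of alike siblings are the $k$-classes, and the selection is faithful.
\end{proof}

We can now prove the main result. The sentence we construct does not have to check that the advice is correct. It only checks the selection that the advice produces.

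\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi=\exists\bar X\,\chi$, where $\chi$ states that
\begin{enumerate}[(i)]
\item the formulas $\kappa$ and $\lambda$ of Lemma~\ref{lem:select} define a selection $(K,\lhd)$,
\item this selection is faithful, and
\item the ordered substructure on $A_K$ satisfies $\varphi$.
\end{enumerate}
Condition (i) is first-order. Given (i), the relation ``alike'' is definable by Lemma~\ref{lem:compare}(b). The condition $|C\cap K|\sim_k|C|$ says that $C\subseteq K$, or that $|C\cap K|\ge e_k$ and $p^k$ divides $|C\setminus K|$. So (ii) is expressible, and it needs no modulo quantifier if $p=1$. For (iii), we relativise $\varphi$ to $A_K$ and replace $<$ by its definition.

If $(\A,\anc)\models\psi$, then some order of $\A$ satisfies $\varphi$, by Lemma~\ref{lem:faithful}. Conversely, suppose that all orders of $\A$ satisfy $\varphi$. Lemma~\ref{lem:select} provides sets $\bar X$ for which (i) and (ii) hold, and then (iii) holds by Lemma~\ref{lem:faithful}. Thus $\psi$ represents $\varphi$.

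For the running time, let $L=k+\|\sigma\|+\log p$. The numbers $\ell_i$ and the number of shapes are at most $2^{\poly(L)}$. Passing from $\preceq_i$ to $\preceq_{i+1}$ uses at most $k$ applications of Lemma~\ref{lem:compare}(a), so it multiplies the size of the formula by at most $2^{\poly(L)}$. There are $k$ such steps. Hence $\kappa$, $\lambda$, and the formulas for (i) and (ii) can be constructed in time $2^{\poly(L)}$. Condition (iii) contains $O(\|\varphi\|)$ formulas of this size.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Guarded second-order logic}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(a)]
Let $\psi$ be the sentence from Theorem~\ref{thm:main}. The parent relation of a depth-first search forest is a set of adjacent pairs, and the reflexive transitive closure of a binary relation is $\MSO$-definable. So we can say: there is a set of adjacent pairs whose reflexive transitive closure $\anc$ is a normal forest, and $\psi$ holds for $\anc$. This sentence represents $\varphi$ on every structure.
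\end{proof}

For a family $\mathbf P$ of sets of natural numbers, let $\FO(\mathbf P)$ be $\FO$ with the quantifiers ``the number of witnesses, minus $j$, belongs to $Q$'', for $Q\in\mathbf P$ and $j\ge0$ \cite{HKS16,KS17}. The condition that governs Hanf normal forms in \cite{HKS16} also governs our containment.

\begin{corollary}
Order-invariant $\FO(\mathbf P)$ is contained in $\CGSO$ on all finite structures if, and only if, every set in $\mathbf P$ is ultimately periodic.
\end{corollary}

\begin{proof}
If all sets in $\mathbf P$ are ultimately periodic, then every $\FO(\mathbf P)$-sentence is equivalent to an $\FO_p$-sentence, where $p$ is a common multiple of the periods involved. So Theorem~\ref{thm:apps}(a) applies.

Conversely, for $Q\in\mathbf P$, the statement $|A|\in Q$ is expressible in $\FO(\mathbf P)$. On structures with empty relations, $\CGSO$ is no stronger than $\CMSO$. If $\CMSO$ expresses this statement there, then $Q$ is ultimately periodic, by Lemma~\ref{lem:pump} below applied to unions of one-element structures.
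\end{proof}

\subsection{Structures that exclude a complete bipartite graph}

On graphs of bounded degeneracy, edge sets can be encoded by vertex sets \cite{Cou03}. A graph that excludes $K_{t,t}$ may have too many edges for such an encoding. We therefore build a special normal forest that can be recovered from a colouring of the vertices.

\begin{lemma}\label{lem:forest}
For every $t\ge1$, there is an $\MSO$-formula $\alpha_t(x,y,\bar Y)$ with the following property. In every structure that excludes $K_{t,t}$, it defines a normal forest for suitable values of $\bar Y$. In this forest, $T(v)$ is connected whenever $v$ has a sibling other than itself.
\end{lemma}

\begin{proof}
\emph{Regions and blocks.} We build a forest of connected sets, called \emph{regions}, from the top down. The top regions are the connected components of the Gaifman graph. In each region $D$, we choose a \emph{pivot} $w$ and write $D=D(w)$.

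The \emph{block} $B(w)$ consists of $w$ and all other elements of $D(w)$ that have at least $t$ neighbours among $w$ and the pivots of the regions above $D(w)$. The child regions of $D(w)$ are the connected components of $D(w)\setminus B(w)$.

In a top region, the pivot is arbitrary. A child region of $D(w)$ contains an element adjacent to $B(w)$, since $D(w)$ is connected. We choose such an element as its pivot $w'$, and we call one neighbour of $w'$ in $B(w)$ the \emph{trigger} of $w'$.

The blocks partition $A$, and the construction ensures the following.
\begin{enumerate}[(1)]
\item Every neighbour of $D(w)$ outside $D(w)$ lies in a block above $B(w)$.
\item Every element of $D(w)$ has fewer than $t$ neighbours among the pivots strictly above $w$.
\item Every element of $B(w)\setminus\{w\}$ has exactly $t$ neighbours among $w$ and the pivots above $w$. We call the set of these neighbours its \emph{name}.
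\end{enumerate}
Since $K_{t,t}$ is excluded, fewer than $t$ elements share a name. We give them distinct indices from $[t]$.

\medskip
\emph{Colours.} We give each element $x$ a colour $\gamma(x)\in[t+1]$. For a pivot $w$, let $\beta(w)$ be the colour of its trigger, or $0$ if $D(w)$ is a top region. We choose the colours so that the following holds.
\begin{enumerate}[(1)]\setcounter{enumi}{3}
\item No neighbour of a pivot $w$ inside $D(w)$ has colour $\beta(w)$.
\end{enumerate}
This can be done block by block, from the top down. When we colour $x\in B(w)$, the values of $\beta$ are known for $w$ and all pivots above it. By (2) and (3), at most $t$ colours are forbidden for $x$.

The sets $\bar Y$ record the pivots, the indices, and the values of $\gamma$ and $\beta$.

\medskip
\emph{Recovering the regions.} Let $u$ be a pivot. Call a set $X\subseteq A$ \emph{$u$-closed} if it contains
\begin{itemize}
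\item every pivot $w\ne u$ all of whose neighbours of colour $\beta(w)$ lie in $X$, and
\item every non-pivot that is adjacent to at least $t$ pivots in $X$.
\end{itemize}
We claim that $A\setminus D(u)$ is the least $u$-closed set.

First, this set is $u$-closed. A pivot $w\ne u$ in $D(u)$ has its trigger in $D(u)$, so the first rule does not demand $w$. By (1) and (2), an element of $D(u)$ is adjacent to fewer than $t$ pivots outside $D(u)$, so the second rule does not demand it either.

Now let $X$ be any $u$-closed set. We show, from the top down, that $X$ contains every block $B(w)$ outside $D(u)$. The blocks above $B(w)$ also lie outside $D(u)$, so they are contained in $X$. By (4) and (1), they contain all neighbours of $w$ of colour $\beta(w)$. Hence $w\in X$, and then $B(w)\subseteq X$ by (3). This proves the claim.

So $x\in D(u)$ iff some $u$-closed set avoids $x$, which is an $\MSO$-condition. The block of $x$ belongs to the smallest region that contains $x$. Thus the blocks, their forest order, and the names are definable as well.

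\medskip
\emph{The forest.} We order each block linearly, starting with its pivot. Two other elements of the block are compared at the highest pivot that lies in exactly one of their names, and by their indices if the names are equal. This order is definable.

For $x\in B(w)$, let $x\anc y$ if $y\in D(w)\setminus B(w)$, or if $y\in B(w)$ and $y$ does not precede $x$. This is a definable forest, and it is normal by (1). A non-pivot is the only child of its predecessor in its block. For a pivot $w$, the set $T(w)=D(w)$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(b)]
Let $\psi$ be the sentence from Theorem~\ref{thm:main}. We state that, for some $\bar Y$, the formula $\alpha_t$ defines a normal forest for which $\psi$ holds. By Lemma~\ref{lem:forest}, this represents $\varphi$ on every structure that excludes $K_{t,t}$.
\end{proof}

\begin{remark}
The exclusion of $K_{t,t}$ is used only to bound the number of elements that share a name. The proof does not cover (Q1) for plain $\MSO$ when arbitrarily large complete bipartite subgraphs are present.
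\end{remark}

\subsection{Order-invariant monadic second-order logic}

For $\MSO$, the period in Lemma~\ref{lem:comp}(c) grows with the number of parameters. Excluding a topological minor ensures that we only ever pump subtrees with few attachments.

\begin{proof}[Proof of Theorem~\ref{thm:apps}(c)]
With an order, $\MSO$ can count modulo $p$ by guessing residues along the order. So $\CMSO$ is contained in order-invariant $\MSO$. For the converse, let $\varphi$ be an $\MSO$-sentence of rank $k$ over $\sigma\cup\{<\}$, and let $h\ge3$. We construct a $\CMSO$-sentence that represents $\varphi$ on all structures that exclude $K_h$ as a topological minor.

\medskip
\emph{Equivalence.} Let $X$ be an ordered set disjoint from $S\subseteq A$. We regard $X$ as a structure that has the order, and one relation for each way of filling some, but not all, argument places of a symbol $R\in\sigma$ with elements of $S$. This includes filling none. Two ordered sets are \emph{equivalent over $S$} if these structures satisfy the same $\MSO$-sentences of rank at most $k$. Parts (a) and (b) of Lemma~\ref{lem:comp} hold for this equivalence, by the usual composition of Ehrenfeucht--Fra\"iss\'e strategies.

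If $|S|<h$, then the number of equivalence classes of such structures is at most some $N$ that is computable from $\sigma$, $h$, and $k$. The classes form a monoid under $+$. Hence sums of $m$ and of $n$ equivalent, pairwise separated sets are equivalent whenever $m,n\ge N$ and $m\equiv n\pmod{N!}$.

\medskip
\emph{Faithfulness.} Fix a normal forest and a selection $(K,\lhd)$. Let $S(v)\subseteq P(v)$ be the set of neighbours of $T(v)$ outside $T(v)$. We now call siblings $v,v'$ \emph{alike} if $v=v'$, or if
\[
 S(v)=S(v'),\qquad |S(v)|<h,\qquad\text{and $T_K(v)$, $T_K(v')$ are equivalent over $S(v)$.}
\]
Then $T_K(v)$ and $T_K(v')$ are also equivalent over $P(v)$, because the additional relations are empty on both.

We now call the selection \emph{faithful} if each class $C$ of alike siblings satisfies two conditions. First, $C\cap K$ is an interval of $\lhd$. Second, either $C\subseteq K$, or $|C\cap K|\ge N$ and $N!$ divides $|C\setminus K|$.

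The proof of Lemma~\ref{lem:faithful} applies to these notions. So the core of a faithful selection is equivalent over $\emptyset$ to some ordering of $\A$. Faithfulness is expressible in $\CMSO$ from $\anc$, $K$, and $\lhd$: to say that two siblings are alike, we quantify over their fewer than $h$ attachments and compare finitely many $\MSO$-sentences.

\medskip
\emph{A definable faithful selection.} Suppose that $\A$ excludes $K_h$ as a topological minor. Then it excludes $K_{t,t}$ for $t=h^2$, and we use the forest of Lemma~\ref{lem:forest}.

Fewer than $\binom h2$ siblings share an attachment set $S$ with $|S|\ge h$. Otherwise, choose $h$ elements of $S$ and join each pair of them through a different one of these subtrees. The subtrees are connected and pairwise disjoint, so this gives a subdivision of $K_h$.

We construct the selection from the leaves upwards. Once it is fixed below a set of siblings, their classes are determined. If a class $C$ has fewer than $N$ elements, we select all of them. Otherwise we select $n$ of them, where $N\le n<N+N!$ and $n\equiv|C|\pmod{N!}$. Then at most
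\[
 c\ =\ \max\{h^2,\ N(N+N!)\}
\]
selected siblings share an attachment set. We number them by distinct elements of $[c]$, so that each class receives consecutive numbers.

We order selected siblings first by their attachment sets, compared at the highest element of the symmetric difference, and then by their numbers. This selection is faithful. It is definable from the forest and from $c$ sets that record the numbers.

The required sentence guesses $\bar Y$ and these $c$ sets. It states that they define a normal forest and a faithful selection whose core satisfies $\varphi$. As in the proof of Theorem~\ref{thm:main}, it represents $\varphi$.
\end{proof}

\section{The lower bound}\label{sec:lower}

It remains to prove Theorem~\ref{thm:apps}(d). We use a well-known pumping property of $\CMSO$. We include the proof because we need the period to depend on the moduli alone.

\begin{lemma}\label{lem:pump}
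Let $\chi$ be a $\CMSO$-sentence whose moduli all divide $M$. There is a number $n_0$ such that every disjoint union of at least $n_0$ structures has $M$ summands whose removal does not change the truth value of $\chi$.
\end{lemma}

\begin{proof}
Rewrite $\chi$ with set variables only. The atoms are $X\subseteq Y$, $X=\emptyset$, $|X|=1$, $|X|\equiv j\pmod M$, and $R(X_1,\dots,X_r)$, where the last one says that $R$ meets $X_1\times\dots\times X_r$.

The $0$-type of a structure with distinguished sets lists the atoms that hold. Its $(q{+}1)$-type is the set of the $q$-types of its expansions by one more set. For fixed $q$ and a fixed number of distinguished sets, the types form a finite commutative semigroup under disjoint union.

We show by induction on $q$ that there is an $N$ with $\theta^{N+M}=\theta^N$ for every $q$-type $\theta$. For $q=0$, we take $N=2$. Suppose that $N$ works for the $q$-types with one more distinguished set, and that there are $s$ such types. For a $(q{+}1)$-type $\theta$, the power $\theta^n$ is the set of all products of $n$ members of $\theta$. Let $n=s(N+M)$. In any product with $n$ or $n+M$ factors, some factor occurs at least $N+M$ times, so $M$ copies of it can be added or removed without changing the product. Hence $\theta^n=\theta^{n+M}$.

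Finally, let $q$ be the rank of the rewritten sentence. Among sufficiently many summands, $N+M$ have the same $q$-type, and we remove $M$ of these.
\end{proof}

\begin{definition}[Web]
For $m,n\ge3$, an \emph{$(m,n)$-web} is a graph obtained from $K_{m,n}$ by subdividing every edge at least once. Its \emph{sides} are the two sides of $K_{m,n}$, and its \emph{threads} are the components that remain when the sides are deleted.
\end{definition}

The sides of a web consist of its vertices of degree at least $3$, so they are unique up to exchange. An $\MSO$-formula can say that a graph is a web with sides $H$ and $C$.

\begin{proof}[Proof of Theorem~\ref{thm:apps}(d)]
The sentence $\varphi$ says that the graph is a web with sides $H$ and $C$, and that there is a set $Z$ with the following properties.
\begin{itemize}
\item For each $c\in C$, there is exactly one $f(c)\in H$ such that the thread between $c$ and $f(c)$ meets $Z$.
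\item The map $f$ sends the first element of $C$ to the first element of $H$, and the last element of $C$ to the last element of $H$.
\item If $c'$ is the successor of $c$ in $C$, then $f(c')$ is the cyclic successor of $f(c)$ in $H$.
\end{itemize}
For any order, such a set $Z$ exists iff $|H|$ divides $|C|$. So $\varphi$ is order-invariant on all graphs. For $m<n$, an $(m,n)$-web satisfies $\varphi$ iff $m$ divides $n$.

Let $\C$ be subgraph-closed and contain a subdivision of every complete graph. A subdivision of $K_{m+n+mn}$ has an $(m,n)$-web as a subgraph. So $\C$ contains an $(m,n)$-web for all $m,n\ge3$.

Suppose that a $\CMSO$-sentence $\chi$ is equivalent to $\varphi$ on $\C$. Let $M$ be a common multiple of its moduli, and let $m=M+3$. Deleting the side $H$ of size $m$ from an $(m,n)$-web leaves $n$ components. We equip these with $m$ unary predicates that mark the neighbours of the $m$ deleted vertices.

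There is a $\CMSO$-sentence $\chi'$, with the same moduli as $\chi$ and independent of $n$, that holds in the disjoint union of these components iff $\chi$ holds in the web. To obtain it, we treat the $m$ deleted vertices by a finite case distinction at each quantifier. Let $n_0$ be the number that Lemma~\ref{lem:pump} provides for $\chi'$.

Choose a multiple $n$ of $m$ with $n\ge n_0$ and $n-M>m$, and take an $(m,n)$-web in $\C$. It satisfies $\varphi$ and hence $\chi$. By Lemma~\ref{lem:pump}, we can delete $M$ of the $n$ components so that $\chi$ still holds. The result is an $(m,n-M)$-web in $\C$. Since $0<M<m$, the number $m$ does not divide $n-M$, so this web does not satisfy $\varphi$. This is a contradiction.
\end{proof}

\end{document}
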